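\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}\newcommand{\Q}{\mathbb Q}
\newcommand{\Sd}{\mathbb S^d}
\newcommand{\A}{\mathcal A}\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathcal P}\newcommand{\TT}{\mathcal T}
\newcommand{\eps}{\varepsilon}\newcommand{\om}{\omega}
\newcommand{\ka}{\kappa}\newcommand{\la}{\lambda}
\newcommand{\lan}{\langle}\newcommand{\ran}{\rangle}
\DeclareMathOperator{\meas}{meas}\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dist}{dist}
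\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}

\title[Klein Gordon on $\Sd$ without external parameters]{KAM for the Klein Gordon equation on $\Sd$ without external parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gr\'ebert and Paturel constructed linearly stable quasi-periodic solutions of the nonlinear Klein Gordon equation on $\Sd$ after adding a multiplier that supplies external parameters. We remove the multiplier. The cubic equation has small linearly stable invariant tori of every finite dimension for every positive mass, including the completely resonant one. The same holds for every analytic nonlinearity $g(u)$ and almost every mass, and for generic $g(x,u)$ and every transcendental mass.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

A KAM theorem needs parameters that move the frequencies. When the PDE is given once and for all, they have to be found among the amplitudes of its solutions. In dimension one this goes back to \cite{KP,P2}. On the torus $\T^d$, the results with external parameters \cite{B,EK} were followed by results without them, see in particular \cite{PP,EGK}.

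Less is known on the sphere. Quasi-periodic solutions of forced equations on homogeneous manifolds were obtained in \cite{BCP}, and linear stability was proved in \cite{CHP} for a Schr\"odinger equation on $SU(2)$ and $SO(3)$. The closest work to ours is that of Gr\'ebert and Paturel \cite{GP}. They consider
$$(\partial_t^2-\Delta+m+\delta M_\rho)u+\eps g(x,u)=0,\qquad x\in\Sd,$$
where $M_\rho$ shifts finitely many eigenvalues by external parameters $\rho$. For most $\rho$, and $\eps$ below a power of $\delta$, they obtain linearly stable quasi-periodic solutions. They leave open the removal of $M_\rho$. We study here the equation with no multiplier,
\begin{equation}\label{KG}
(\partial_t^2-\Delta+m)u+g(x,u)=0,\qquad x\in\Sd,\quad d\ge2,\quad m>0,
\end{equation}
where $g=O(u^2)$ is real analytic near $\Sd\times\{0\}$. For \eqref{KG} one knows almost global existence \cite{BDGS} and, in the completely resonant case on $\mathbb S^3$, time periodic solutions \cite{CS,BLS,Si,FM}. We know of no earlier construction of linearly stable tori of arbitrary dimension.

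\medskip

Three difficulties appear. First, the Birkhoff normal form is not integrable inside an eigenspace. The other modes of an excited eigenspace form a \emph{slow block}, whose frequencies tend to zero with the amplitude. If $g=g(u)$, rotation invariance even makes this block degenerate. In that case we excite the harmonics $(x_1+ix_2)^a$. All slow modes then carry angular momentum of the same sign, and the dangerous terms are absent. (Conservation of momentum was used to remove resonances on $\T^d$ in \cite{GY}.) Without symmetry we work at a local maximum of the normal form.

Second, for some masses the linear frequencies are resonant, and for $m=(d-1)^2/4$ they are all half-integers. For the cubic equation we start from a spatially constant periodic solution, as Yuan \cite{Y} did on the circle. The linearized equation is a Lam\'e equation. We prove that its Floquet exponents are linearly independent functions of the amplitude, so that degenerate KAM theory in the spirit of \cite{R,BBM} applies.

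Third, the multiplicities are unbounded. We solve the homological equation by a weighted time average along the linear flow. This is the Fourier method of Bhatia, Davis and McIntosh \cite{BDM} for Sylvester equations; related averages appear in \cite{BGMR,DJY}. The estimate does not depend on the size of the blocks, and the special matrix norms of \cite{GP} are not needed.

\medskip

We now state the results. The sphere carries its normalized measure. Let $E_j$ be the space of complex spherical harmonics of degree $j\in\N=\{0,1,\dots\}$, and
$$e_j=j(j+d-1),\qquad \la_j=\sqrt{e_j+m},\qquad \Lambda=(-\Delta+m)^{1/2}.$$
Let $\PP_l$ be the space of real polynomials of degree at most $l$ on $\Sd$. Fix $s>d/2$. In the variable $\psi=(\Lambda^{1/2}u-i\Lambda^{-1/2}\dot u)/\sqrt2\in H^s(\Sd,\C)$, with components $\psi_j\in E_j$, equation \eqref{KG} reads $\dot\psi=i\partial_{\bar\psi}H$, where
\begin{equation}\label{H}
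H=\sum_j\la_j\|\psi_j\|^2+\int_{\Sd}G\Big(x,\Lambda^{-1/2}\frac{\psi+\bar\psi}{\sqrt2}\Big)dx,\qquad G=\int_0^ug.
\end{equation}

\begin{definition}
A \emph{stable $n$-torus} is the set $\{r=0,\ z=0\}$ in a real analytic symplectic chart $(\theta,r,z)$ of $H^s$, with $(\theta,r)\in\T^n\times\R^n$, in which
$$H=c+\lan\om,r\ran+\lan Qz,z\ran+O\big(|r|^2+|r|\|z\|_s+\|z\|_s^3\big).$$
Here $\om$ has rationally independent components, and $Q$ is Hermitian and block diagonal with finite blocks.

A family of tori $\TT_\xi$, indexed by an open cone of actions $\xi$, \emph{persists} if for all $\xi$ in a Borel subset of density one at the origin in this cone there is a stable torus of the same dimension within Hausdorff distance $|\xi|^{5/8}$ of $\TT_\xi$ in $H^s$.
\end{definition}

A stable torus is filled with quasi-periodic solutions with $n$ frequencies. They are smooth in $x$ by elliptic regularity. The normal linearized flow is $e^{itQ}$, which is the linear stability of \cite{GP}. No symmetry is imposed on the perturbations of the solution.

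Throughout, $\A\subset\N$ is a set of $n\ge1$ levels, and $\Psi_a\in E_a$ is the function $(x_1+ix_2)^a$ normalized in $L^2$.

Our first result holds for every mass. For $\gamma=\pm1$, let $u_\alpha(t)$ be the periodic solution of $\ddot u+mu+\gamma u^3=0$ of small amplitude $\alpha$. Let $v_a$ be the Floquet solution \eqref{va} of $\ddot v+(\la_a^2+3\gamma u_\alpha^2)v=0$. Denote by $\TT_{\alpha,\xi}$ the $n$-torus swept out by the functions
$$u_\alpha(t)+\sum_{a\in\A\setminus\{0\}}\sqrt{2\xi_a}\,\re\big(e^{i\theta_a}v_a(t)\Psi_a(x)\big)$$
together with their time derivatives.

\begin{theorem}\label{cubic}
Let $g=\pm u^3$ and let $m>0$ be arbitrary. Let $n\ge2$, $0\in\A$, and $e_a\ne3m$ for $a\in\A$. For almost every small $\alpha>0$ the tori $\TT_{\alpha,\xi}$, $\xi\in(0,\infty)^{n-1}$, persist.
\end{theorem}

The condition $e_a\neq3m$ excludes at most one level. So for every mass there are stable tori of every dimension $n\ge2$ in every neighbourhood of zero. This includes the conformal cubic wave equation on $\R\times\mathbb S^3$.

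The next two results concern the linear tori
\begin{equation}\label{tori}
\TT_\xi=\Big\{\sum_{a\in\A}e^{i\theta_a}\sqrt{\xi_a}\,\Psi_a:\ \theta\in\T^n\Big\}.
\end{equation}

\begin{theorem}\label{allg}
Let $g=g(u)$ be arbitrary. For almost every $m>0$ and every $\A$, the tori $\TT_\xi$, $\xi\in(0,\infty)^n$, persist.
\end{theorem}

\begin{theorem}\label{allm}
Let $g=g(u)=\gamma u^3+O(u^4)$ with $\gamma\ne0$, and let $m\ne(d-1)^2/4$. For every $n$ there are a set $\A$ of $n$ levels and a nonempty open cone on which the tori $\TT_\xi$ persist.
\end{theorem}

Finally we treat the class of nonlinearities of \cite{GP}, with no symmetry.

\begin{theorem}\label{generic}
Let $m$ be transcendental, let $\A$ be arbitrary, and write $g=g_2(x)u^2+g_3(x)u^3+O(u^4)$. For every $g_2$ there is an open dense set $\mathcal G\subset\PP_{4\max\A}$ with the following property. If the orthogonal projection of $g_3$ lies in $\mathcal G$, then on a nonempty open cone the tori \eqref{tori} persist, with $\Psi_a$ replaced by suitable unit vectors $\Psi_a(\xi)\in E_a$.
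\end{theorem}

We do not reach all masses and all nonlinearities at once. In particular we do not treat $m=(d-1)^2/4$ with higher order terms, nor a non-generic dependence on $x$.

Section \ref{sec2} states an abstract KAM theorem, and Section \ref{sec3} deduces the four results from it. Sections \ref{sec4}--\ref{sec6} prove it, with an iteration of the type used in \cite{P1}. The appendix contains three nondegeneracy lemmas.

\section{Setting and abstract KAM theorem.}\label{sec2}

\noindent\textbf{Phase space.} Let $E_*$ be a finite dimensional Hermitian space, the slow block. Put $\mathcal L=\{*\}\cup(\N\setminus\A)$, $w_*=1$ and $w_j=1+j$. Let $Y_s$ be the space of sequences $z=(z_j\in E_j)_{j\in\mathcal L}$ with $\|z\|_s^2=\sum w_j^{2s}\|z_j\|^2<\infty$. Hamilton's equations are
$$\dot\theta=\partial_rf,\qquad\dot r=-\partial_\theta f,\qquad\dot z=i\partial_{\bar z}f.$$
We write $X_f$ for this vector field, $\Phi_f^t$ for its flow, and $\{f,g\}=df(X_g)$. We complexify by treating $\zeta=(z,\bar z)$ as two independent variables. For $0<\sigma,\mu\le1$ set
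\begin{gather*}
\OO(\sigma,\mu)=\{|\im\theta|<\sigma,\ |r|<\mu^2,\ \|\zeta\|_s<\mu\},\\
|(\theta,r,\zeta)|_{\mu,s}=\max\big(|\theta|,\mu^{-2}|r|,\mu^{-1}\|\zeta\|_s\big).
\end{gather*}

\noindent\textbf{Regularizing Hamiltonians.} Hamiltonians are real, holomorphic on $\OO(\sigma,\mu)$, and of class $C^p$, $p\ge1$, in a parameter $\eta$ ranging over a compact box $\D$. We call $f$ \emph{regularizing} if $X_f$ is holomorphic for the norm $|\cdot|_{\mu,s+1}$ on its values, and
$$[f]_{\sigma,\mu}=\sum_{|l|\le p}\frac1{l!}\sup_{\OO(\sigma,\mu)\times\D}|\partial_\eta^lX_f|_{\mu,s+1}<\infty .$$
Give $r$ degree $2$ and $\zeta$ degree $1$. The \emph{jet} $f^T$ is the part of the Taylor series of $f$ of degree at most $2$.

\smallskip
\noindent\textbf{Normal forms and symmetry.} A \emph{normal form} is a Hamiltonian
$$h=\lan\om(\eta),r\ran+\sum_{j\in\mathcal L}\lan Q_j(\eta)z_j,z_j\ran,\qquad Q_j\text{ Hermitian}.$$
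We put $\Sigma_j=\{0\}\cup\spec Q_j\cup\spec(-Q_j)$, and
$$d(h,h')=|\om-\om'|_{C^p}+\sup_jw_j\|Q_j-Q'_j\|_{C^p}.$$
We are given a compact group $\Gamma$, possibly trivial. It acts by translations on $\theta$, trivially on $r$, and unitarily on each block $E_j$, $j\in\mathcal L$.

\subsection{Hypotheses.} They involve constants $c_0,C_0,M>0$, $0<\beta\le1$ and the small parameter $\eps$.

\smallskip
\noindent\textbf{Hypothesis A1 (asymptotics).} We have $|\om|_{C^p},\|Q_*\|_{C^p}\le C_0$ and $\|Q_*\|\le c_0$. For distinct $j,j'\in\N\setminus\A$,
$$\big\|Q_j-j-\tfrac{d-1}2\big\|_{C^p}\le C_0/w_j,\qquad Q_j\ge2c_0,\qquad\dist(\spec Q_j,\spec Q_{j'})\ge c_0 .$$

\noindent\textbf{Hypothesis A2 (slow block).} Either $Q_*\le-2\eps^{1/(8p+8)}$, or $\Gamma$ contains a circle whose weights on $E_*$ are all negative.

\smallskip
\noindent\textbf{Hypothesis A3 (Melnikov conditions in measure).} For every $\Gamma$-invariant normal form $h'$ with $d(h,h')\le\sqrt\eps$, and all $k\in\Z^n\setminus\{0\}$, $\ell\in\Z$, $j,j'\in\mathcal L$ and $\ka>0$,
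\begin{align*}
\meas\{\eta:\dist(\lan k,\om'\ran,\Sigma'_j+\Sigma'_{j'})<\ka\}&\le M(w_jw_{j'})^d\ka^\beta,\\
\meas\{\eta:|\lan k,\om'\ran+\ell|<\ka\}&\le M\ka^\beta .
\end{align*}

\subsection{The abstract KAM theorem.}

\begin{theorem}\label{KAM}
Let $\upsilon=\beta^2/(64(d+1)(p+1))$. There is $\eps_*>0$, depending only on $\A,d,s,p,\beta,\sigma,c_0,C_0$ and $\dim E_*$, such that the following holds. Let $h$ and $f$ be $\Gamma$-invariant, let $h$ satisfy A1--A3, and let $[f]_{\sigma,\mu}\le\eps\le\eps_*$. Then there is a closed set $\D'\subset\D$ with
$$\meas(\D\setminus\D')\le M\eps^\upsilon ,$$
and for $\eta\in\D'$ there is a real analytic symplectic diffeomorphism $\Phi$ from $\OO(\sigma/2,\mu/2)$ onto an open subset of $\OO(\sigma,\mu)$, such that $|\Phi-\mathrm{Id}|_{\mu,s}\le\sqrt\eps$ and $((h+f)\circ\Phi)^T$ is, up to a constant, a normal form with rationally independent frequencies.
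\end{theorem}

\section{Applications to Klein Gordon on $\Sd$.}\label{sec3}

\subsection{Coordinates and divisors.}\label{coord}
The gradient of the integral in \eqref{H} is $\Lambda^{-1/2}g(x,u)/\sqrt2$, and $u\in H^{s+1/2}$, which is an algebra. So this gradient is analytic from a neighbourhood of $0$ in $H^s$ to $H^{s+1}$. We call such functions of $\psi$ regularizing as well.

Given $\nu>0$, $\xi\in(0,\infty)^n$ and unit vectors $\Psi_a\in E_a$, we set
\begin{equation}\label{aa}
\psi_a=\nu e^{i\theta_a}\Big(\sqrt{\xi_a+r_a-\|z_a\|^2}\,\Psi_a+z_a\Big)\ \ (a\in\A),\qquad\psi_j=\nu z_j\ \ (j\notin\A),
\end{equation}
where $z_a\in E_a\cap\Psi_a^\perp$ and $z_*=(z_a)_{a\in\A}$. Then $\|\psi_a\|^2=\nu^2(\xi_a+r_a)$ and
$$\nu^{-2}\im\lan d\psi,\psi\ran=\lan\xi+r,d\theta\ran+\im\lan dz,z\ran .$$
So these are canonical coordinates for the Hamiltonian $\nu^{-2}H$.

If $g=g(u)$ we take the $\Psi_a$ of the introduction, and $\Gamma=SO(2)\times O(d-1)$ acting on $\R^2\times\R^{d-1}$. The weights of $SO(2)$ on $E_a$ lie in $[-a,a]$, and the weight $a$ occurs only on $\C\Psi_a$. The rotation by $\varphi$ shifts $\theta_a$ by $a\varphi$, so its weights on $z_a$ lie in $[-2a,-1]$. \emph{Thus A2 holds.} Moreover, by separation of variables, each $E_j$ is a sum of pairwise inequivalent irreducible representations of $\Gamma$. By Schur's lemma an invariant $Q_j$, $j\ne*$, is scalar on each of them.

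To prove persistence on a cone, it suffices to find around each of its points a cube $\mathcal K$ with the following property. As $\nu=2^{-l}\to0$, the proportion of $\xi\in\mathcal K$ for which a stable torus lies within $O(\nu^{3/2})$ of $\TT_{\nu^2\xi}$ tends to $1$. Indeed, finitely many such cubes cover the part of the cone in the unit ball up to an arbitrarily small measure.

Let $\Omega_j=j+\frac{d-1}2+o(1)$ be real numbers and $\om=(\Omega_a)_{a\in\A}$. The \emph{divisors} are
\begin{equation}\label{div}
\lan k,\om\ran+\iota\Omega_j+\iota'\Omega_{j'},\qquad k\in\Z^n,\quad j,j'\notin\A,\quad\iota,\iota'\in\{0,\pm1\}.
\end{equation}
We omit the trivial ones, for which $k=0$ and the other terms are absent or cancel identically. If a divisor with fixed $k$ is bounded and involves a large index, then both indices are large and $\iota=-\iota'$. It is then close to $\lan k,\om\ran+\Z$, and to $\Z\setminus\{0\}$ if $k=0$. Hence:
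\begin{equation}\label{gap}
\begin{gathered}\text{if $k=0$ or $\lan k,\om\ran\notin\Z$, the nonzero divisors with this $k$}\\ \text{are bounded away from $0$.}\end{gathered}
\end{equation}

\subsection{One-parameter families.}
Let $\tau$ range over an open interval $\mathcal I$. We consider Hamiltonians of one of the two types
\begin{align}
&\sum_{j\ge0}\Omega_j(\tau)\|\psi_j\|^2+F,&&F=O(\|\psi\|_s^3),\label{I}\\
&\Omega_0(\tau)r_0+\sum_{j\ge1}\Omega_j(\tau)\|\psi_j\|^2+F,&&F=O(r_0^2+|r_0|\|\psi\|_s^2+\|\psi\|_s^3).\label{II}
\end{align}
Here $F$ is analytic in all its variables and in $\tau$, regularizing, and invariant under rotations of $\Sd$. In \eqref{II} the level $0\in\A$ is already in action-angle variables $(\theta_0,r_0)$. In that case $\TT_\xi$ is the product of the circle $r_0=0$ with the torus \eqref{tori} built on $\A\setminus\{0\}$.

\begin{proposition}\label{family}
Assume that the $\Omega_j$ are positive and analytic, and that the functions $w_j(\Omega_j-j-\frac{d-1}2)$ and each of their derivatives are bounded on compact subintervals, uniformly in $j$. Assume that each of the two families of functions $(\Omega_j)_{j\ge0}$ and $(1,(\Omega_a)_{a\in\A})$ is linearly independent over $\R$. Then for almost every $\tau$ the tori $\TT_\xi$ persist on the whole positive orthant.
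\end{proposition}

\begin{proof}
By analyticity, all but countably many $\tau_0$ have the following three properties: no divisor vanishes at $\tau_0$; $\lan k,\om(\tau_0)\ran\notin\Z$ for $k\ne0$; and the Wronskian of $(\Omega_a')_{a\in\A}$ is nonzero at $\tau_0$. Fix such a $\tau_0$.

Let $\varphi$ denote a divisor \eqref{div} or a function $\lan k,\om\ran+\ell$ with $k\ne0$. The derivatives of the $\Omega_j$ are uniformly bounded. So the Wronskian condition and \eqref{gap} give $K_0$, $c>0$ and a compact interval $\mathcal I'$ around $\tau_0$ on which
\begin{equation}\label{trans}
\max_{1\le l\le n}|\varphi^{(l)}|\ge c|k|\quad\text{if }|k|>K_0,\qquad\quad|\varphi|\ge c\quad\text{if }|k|\le K_0 .
\end{equation}

Let $\mathcal K$ be a compact cube in the open orthant, and $\eta=(\tau,\xi)\in\D=\mathcal I'\times\mathcal K$. Use \eqref{aa}, and in case \eqref{II} replace $r_0$ by $\nu^2r_0$. We obtain $h+f$ with $Q_j=\Omega_j$, $Q_*=0$ and $[f]_{\sigma,\mu}\le\eps=C\nu$, where $\sigma,\mu$ are fixed. We take $p=nD^2+1$ with $D=\max(1,\dim E_*)$. Hypotheses A1 and A2 hold. For $|k|\le K_0$ and small $\nu$, so does A3, because the sets in question are empty when $\ka<c/2$.

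Let $|k|>K_0$, $\ka\le1$, and let $h'$ be as in A3. Each block $Q'_j$, $j\ne*$, splits into at most $Cw_j^{d-1}$ scalar ones. So the numbers to be bounded below are the eigenvalues of at most $C(w_jw_{j'})^{d-1}$ Hermitian matrices $\mathsf L$, of the form
$$\mathsf L=\varphi\,\mathrm{Id}+O(\sqrt\eps|k|)\ \text{ in }C^p,\qquad\text{of size }D'\le D^2 .$$
When both indices are $*$, we use the sum $\pm Q'_*\otimes1\pm1\otimes Q'_*$.

Fix $\xi$. If $\mathsf L$ has an eigenvalue in $(-\ka,\ka)$ for some $\tau$, then $|\varphi|_{C^p}\le C|k|$. Therefore
$$\det(\mathsf L/|k|)=(\varphi/|k|)^{D'}+O(\sqrt\eps)\quad\text{in }C^p .$$
By \eqref{trans}, the function $(\varphi/|k|)^{D'}$ vanishes to order at most $nD'<p$ at each point. By compactness of the set of possible Taylor polynomials, one of its derivatives of order $<p$ is at least $c'>0$ in modulus, uniformly. For small $\nu$ the same holds for the determinant, with $c'/2$.

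We use the following classical lemma \cite{R}: if $|\phi|_{C^p(\mathcal I')}\le C$ and $\max_{0\le l<p}|\phi^{(l)}|\ge c'$ everywhere, then $\meas\{|\phi|\le\ka\}\le C'\ka^{1/p}$. An eigenvalue in $(-\ka,\ka)$ forces $|\det(\mathsf L/|k|)|\le C\ka$. Hence A3 holds with $\beta=1/p$ and with $M$ independent of $\nu$.

Theorem \ref{KAM} gives stable tori for $\eta$ outside a set of measure $O(\nu^\upsilon)$. On such a torus the unscaled normal coordinates are $O(\nu^{3/2})$, and the angles cover $\T^n$. So it lies within $O(\nu^{3/2})$ of $\TT_{\nu^2\xi}$. The excluded measures are summable along $\nu=2^{-l}$. By Fubini's theorem, for almost every $\tau\in\mathcal I'$ the measure of the excluded $\xi\in\mathcal K$ tends to $0$. Countably many pairs $(\mathcal I',\mathcal K)$ suffice to conclude.
\end{proof}

\begin{proof}[Proof of Theorem \ref{allg}]
Apply Proposition \ref{family} to \eqref{H} with $\tau=m$. The functions $1$ and $\sqrt{e_j+m}$ are linearly independent, since the branch points $-e_j$ are distinct. There are only countably many sets $\A$.
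\end{proof}

\subsection{The cubic equation.}\label{lame}
Let $g=\gamma u^3$ with $\gamma=\pm1$. Put $\tau=\gamma\alpha^2$, $\E=m\tau/2+\tau^2/4$ and $y=\gamma u_\alpha^2$. Then
$$\dot y^2=8\E y-4my^2-2y^3 .$$
Let $\Omega_0(\tau)$ be the frequency of $u_\alpha$, and $\theta_0=\Omega_0t$. On $E_j$, $j\ge1$, the equation linearized at $u_\alpha$ is
\begin{equation}\label{hill}
\ddot v+Wv=0,\qquad W=e+m+3y,\qquad e=e_j .
\end{equation}
We solve it by Hermite's method \cite[Ch.~23]{WW}. Set $\E_1=e(e-3m)/9$, $\E_2=(e-3m)(e+m)/12$, and
$$P_j=1-\frac{y^2+(2m-\frac23e)y}{4(\E-\E_1)},\qquad L_j^2=\frac{4e}3\,\frac{\E-\E_2}{\E-\E_1}.$$
Substitution gives $\dddot P_j+4W\dot P_j+2\dot WP_j=0$. Hence $\frac12P_j\ddot P_j-\frac14\dot P_j^2+WP_j^2$ is constant, and its value at $y=0$ is $L_j^2$. It follows that
\begin{equation}\label{va}
v_j=\sqrt{P_j/L_j}\,\exp\Big(i\int L_j/P_j\,dt\Big)
\end{equation}
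solves \eqref{hill}.

For $\tau$ in a fixed complex disc around $0$ and $\theta_0$ in a fixed strip, we have $P_j=1+O(|\tau|/e_j)$ and $L_j^2=\la_j^2+O(|\tau|/e_j)$, uniformly in $j$. This includes the case $e=3m$, where $P_j=1-y^2/(4\E)$ and $L_j^2=4m$. Let $\Omega_j$ be the time average of $L_j/P_j$, and let $\vartheta_j(\theta_0)$ be the time primitive of $L_j/P_j-\Omega_j$ with zero mean. Then $\Omega_j-\la_j$ and $\vartheta_j$ are holomorphic and $O(|\tau|/j)$.

\begin{proof}[Proof of Theorem \ref{cubic}]
Write $u=u_0+v$, where $u_0$ is the mean of $u$. Then $H$ is the energy of the oscillator $u_0$ plus
$$\frac12\int\big(\dot v^2+|\nabla v|^2+(m+3\gamma u_0^2)v^2\big)+\gamma\int\big(u_0v^3+v^4/4\big).$$
Put the oscillator in action-angle variables $(\theta_0,r_0)$, with $r_0=0$ on $u_\alpha$. For the component $u_j$ of $u$ in $E_j$, $j\ge1$, set
$$\tilde\psi_j=\frac{e^{-i\vartheta_j}}{\sqrt2}\Big(\sqrt{L_j/P_j}\,u_j-i\sqrt{P_j/L_j}\,\Big(\dot u_j-\frac{\dot P_j}{2P_j}u_j\Big)\Big),$$
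with the coefficients viewed as functions of $\theta_0$. This defines real linear symplectic maps $\psi=U(\theta_0)\tilde\psi$. They commute with rotations, and $U-\mathrm{Id}=O(1/j)$ on $E_j$. Together with
$$r_0=\tilde r_0-\im\lan U'(\theta_0)\tilde\psi,U(\theta_0)\tilde\psi\ran$$
they preserve the form $r_0d\theta_0+\im\lan d\psi,\psi\ran$. The quadratic form added to $\tilde r_0$ is regularizing.

In the new variables \eqref{hill} becomes $\dot{\tilde\psi}_j=i\Omega_j\tilde\psi_j$. Thus, up to a constant, $H$ has the form \eqref{II}. Lemma \ref{indep} gives the two independence assumptions, and Proposition \ref{family} applies. In the original variables its tori lie within $O(|\xi|)$ of $\TT_{\alpha,\xi}$.
\end{proof}

\subsection{Birkhoff normal form.}\label{birk}
From now on $m$ is fixed, $\la=(\la_a)_{a\in\A}$, and the divisors \eqref{div} are those of $\Omega_j=\la_j$. Write $\psi=\psi_\A+\psi_\perp$ according to whether the level is in $\A$. Set
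$$\phi_a=\psi_a/\sqrt{2\la_a},\qquad\rho_a=|\phi_a|^2,\qquad\rho=\sum_{a\in\A}\rho_a .$$
The torus $\T^n$ acts by $\psi_a\mapsto e^{i\theta_a}\psi_a$.

\begin{lemma}\label{BNF}
Let $N\ge4$. Assume that for $0<|k|\le N$ we have $\lan k,\la\ran\notin\Z$ and no divisor vanishes. Then an analytic symplectic map $\psi\mapsto\psi+O(\|\psi\|_s^2)$, which commutes with the rotations preserving $H$, transforms $H$ into
$$\sum_j\la_j\|\psi_j\|^2+Z(\psi_\A)+\sum_{j\notin\A}\lan B_j(\psi_\A)\psi_j,\psi_j\ran+R_1+R_2 .$$
All terms but the first are regularizing, $R_1=O(\|\psi_\perp\|_s^3)$ and $R_2=O(\|\psi\|_s^{N+1})$. The functions $Z$ and $B_j$ are $\T^n$-invariant polynomials, $w_jB_j=O(\|\psi_\A\|^2)$ uniformly in $j$, and $Z=Z_4+O(\|\psi_\A\|^6)$ with
\begin{equation}\label{Z4}
Z_4=Z^0+\frac32\int g_3\Big(2\rho^2-\sum_a\rho_a^2\Big).
\end{equation}
The quartic form $Z^0$ depends only on $g_2$ and $m$. If $g_2=0$ then $Z^0=0$, and the quadratic part of $B_j$ is the compression to $E_j$ of multiplication by $3g_3\rho/\la_j$.
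\end{lemma}

\begin{proof}
We normalize the degrees $l=3,\dots,N$ in turn. Let $F$ be the part of the term of degree $l$ which has degree at most $2$ in $\psi_\perp$. Under the flow of $h=\sum\la_j\|\psi_j\|^2$, its monomials oscillate with frequencies \eqref{div}, $|k|\le N$. By \eqref{gap}, the nontrivial ones exceed some $\ka>0$ in modulus.

Define $S$ by \eqref{S} below. The flow of $h$ is an isometry of $H^s$ and of $H^{s+1}$, so $S$ is a regularizing polynomial. As in Proposition \ref{homo}, $F+\{h,S\}$ is the sum of the monomials of $F$ with trivial divisor. These have the form of $Z$ or of $\lan B_j\psi_j,\psi_j\ran$. By Lemma \ref{flow}, applied on a small ball, composition with $\Phi_S^1$ creates only regularizing terms of higher degree.

The bound on $w_jB_j$ follows from the gain of one derivative. The formulas in degree four come from averaging $\frac14\int g_3u^4$ over the phases of the $\psi_j$.
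\end{proof}

We shall use Theorem \ref{KAM} with $p=\beta=1$. Fix $N$, depending only on $d$, such that $(N-1)/3>\max(32,2/\upsilon)$.

Insert \eqref{aa} in the normal form of Lemma \ref{BNF}. In both proofs below, the jet of the first three terms is a normal form $h$, up to a constant. It satisfies
\begin{equation}\label{exp}
\begin{gathered}\om=\la+\nu^2\nabla V(\xi)+O(\nu^4)\ \text{ in }C^1,\qquad\det V''\ne0,\\
\|Q_*\|_{C^1}+\sup_{j\neq*}w_j\|Q_j-\la_j\|_{C^1}\le C\nu^2 ,\end{gathered}
\end{equation}
for some function $V$. The rest $f$ is the sum of a bounded Hamiltonian with zero jet and of a term $O(\nu^{N-1})$. By Lemma \ref{jets}, the choice $\mu=\nu^{(N-1)/3}$ gives
$$[f]_{\sigma,\mu}\le\eps=C\nu^{(N-1)/3},\qquad\eps^{1/16}=o(\nu^2).$$
Hypothesis A1 is clear.

We check A3 on a cube $\D$ on which $V''$ is almost constant, assuming $\lan k,\la\ran\notin\Z$ for all $k\ne0$. For each $k$ there is a unit direction along which the derivative of $\lan k,\om'\ran$ is at least $c\nu^2|k|$. The ordered eigenvalues of the $Q'_j$ are $C\nu^2$-Lipschitz. So there is $K_0$ such that, for $|k|>K_0$, each perturbed divisor increases along this direction with slope at least $c\nu^2$. It is then smaller than $\ka$ in modulus only on a set of measure $C\ka/\nu^2$. For $|k|\le K_0$, the perturbation of a \emph{nonzero} divisor stays away from $0$ by \eqref{gap}. Here the eigenvalues of $\pm Q'_*$ count as perturbations of a term with $\iota=0$.

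Thus A3 holds with $M=C\nu^{-2}$, provided the perturbations of the \emph{vanishing} divisors, if there are any, are also monotone with slope $c\nu^2$. Since $M\eps^\upsilon\to0$, Theorem \ref{KAM} then yields stable tori for a proportion of parameters tending to $1$. They lie within $O(\nu^2)$ of $\TT_{\nu^2\xi}$. It remains to check \eqref{exp}, A2 and this proviso.

\begin{proof}[Proof of Theorem \ref{generic}]
The $m+e_j$ are distinct primes of $\Q[m]$. So $1$ and the $\la_j$ are linearly independent over $\Q$, and no divisor vanishes.

Call $\xi$ \emph{regular} if $Z_4$ has a nondegenerate local maximum on the quotient $\{\|\psi_a\|^2=\xi_a\}/\T^n$, and the corresponding critical value $V$ satisfies $\det V''(\xi)\ne0$. By Lemma \ref{dense}, a regular point exists when the projection of $g_3$ lies in an open dense set $\mathcal G$. By homogeneity the maximum continues over an open cone of regular points. This defines $\Psi_a(\xi)$.

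Let $\D$ be a small cube in this cone. By the implicit function theorem, $\nu^{-4}Z(\nu\,\cdot)=Z_4+O(\nu^2)$ has a nearby nondegenerate maximum $(\sqrt{\xi_a}\Psi_a(\xi,\nu))_a$, smooth in $(\xi,\nu)$. Use these vectors in \eqref{aa}, with smooth unitary frames of their orthogonal complements. The jet of $\nu^{-2}Z$ is independent of $\theta$. Up to a constant it equals
$$\nu^2\lan\nabla V+O(\nu^2),r\ran+\nu^2q(z_*),$$
where $q$ is a negative definite real quadratic form.

Let $\mathsf K$ be the matrix of the linear vector field $X_{-q}$. Then $\mathsf K(-\mathsf K^2)^{-1/2}$ is a complex structure which is compatible with the symplectic form, preserves $q$, and depends smoothly on $(\xi,\nu)$. In a smooth unitary basis for it, $q$ is Hermitian. We obtain a normal form satisfying \eqref{exp}, with $Q_*\le-c\nu^2$. So A2 holds with $\Gamma$ trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{allm}]
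Choose $\A$ among the levels provided by Lemma \ref{arith}, with $a_0=\min\A$ large. Then Lemma \ref{BNF} applies with our $N$. We use the symmetric coordinates of \S\ref{coord}, so A2 holds. The jet of $Z$ is independent of $\theta$. By symmetry it has no term of type $z_*$ or $z_*z_*$, so it is a normal form up to a constant.

Let $I_j=\int(x_1^2+x_2^2)^j$, so that $I_j\sim c\,j^{-(d-1)/2}$. Take as parameter $\eta\in[1,2]^n$, defined by $\xi_a=2\la_aI_a\eta_a$. On the torus $\TT_\xi$ we have $\rho_a=\eta_a(x_1^2+x_2^2)^a\le2$. By \eqref{Z4},
$$\om_a=\la_a+\frac{3\gamma\nu^2}{\la_a}\sum_{b\in\A}\mathsf M_{ab}\eta_b+O(\nu^4),\qquad\mathsf M_{ab}=2^{-\delta_{ab}}\frac{I_{a+b}}{I_a}\in[0,1].$$
Let $a_0$ and the ratios of consecutive elements of $\A$ tend to infinity. Then $\mathsf M$ tends to a fixed triangular matrix with diagonal entries $2^{-(d+1)/2}$. We may therefore assume $\|\mathsf M^{-1}\|\le C(n,d)$, and \eqref{exp} follows.

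Consider a vanishing divisor. By Lemma \ref{arith}, $\max_a|k_a|/\la_a$ is bounded below in terms of $m$ and $d$. So $\lan k,\om\ran$ has slope at least $c_1\nu^2$ in some direction, with $c_1$ independent of $\A$. The blocks involved are $*$ and levels $j>a_0$. For these blocks, Lemma \ref{BNF} and the bound $|x_1+ix_2|\le1$ give
$$\|\nabla_\eta Q_j\|\le C_1\nu^2/\la_{a_0}+O(\nu^4),\qquad C_1=C_1(n,\gamma).$$
Indeed, each factor $z_b$ enters $Z_4$ and the term with $B_j$ with a weight $(2\la_b)^{-1/2}$, and the square roots in \eqref{aa} contribute $-\nu^2\sum\partial_{\xi_a}V\|z_a\|^2$. For $a_0$ large the slope of $\lan k,\om\ran$ dominates, which is the proviso. The tori persist on the cone generated by the open cube.
\end{proof}

\section{Poisson brackets and Hamiltonian flows.}\label{sec4}

\begin{lemma}\label{jets}
Let $f$ be regularizing. Then
\begin{align*}
[f^T]_{\sigma,\tau\mu}&\le3[f]_{\sigma,\mu}&&(\tau\ge1),\\
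[f]_{\sigma,\tau\mu}\le\tau^{-2}[f]_{\sigma,\mu},\qquad[f-f^T]_{\sigma,\tau\mu}&\le2\tau[f]_{\sigma,\mu}&&(\tau\le1/2).
\end{align*}
For $0\le\delta<\sigma$, the $k$-th Fourier mode of $f$ has norm at most $e^{-|k|\delta}[f]_{\sigma,\mu}$ on $\OO(\sigma-\delta,\mu)$, where $|k|=\sum|k_a|$.
\end{lemma}

\begin{proof}
The part $f_l$ of degree $l$ is the mean over $t$ of $e^{-ilt}f(\theta,e^{2it}r,e^{it}\zeta)$. So $[f_l]_{\sigma,\mu}\le[f]_{\sigma,\mu}$. By homogeneity, $[f_l]_{\sigma,\tau\mu}=\tau^{l-2}[f_l]_{\sigma,\mu}$. Summing over $l\le2$ or over $l\ge3$ gives the bounds on $f^T$ and $f-f^T$. The bound on $f$ follows from the definition of the norm, and the last claim from a shift of contour.
\end{proof}

\begin{lemma}\label{flow}
There are constants $c,C>0$ such that, for $0<\delta<\sigma/2$,
$$[\{f,g\}]_{\sigma-\delta,(1-\delta)\mu}\le C\delta^{-1}[f]_{\sigma,\mu}[g]_{\sigma,\mu}.$$
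If $[S]_{\sigma,\mu}\le c\delta$ and $|t|\le1$, then $\Phi_S^t$ maps $\OO(\sigma-\delta,(1-\delta)\mu)$ into $\OO(\sigma,\mu)$, and
$$|\Phi_S^t-\mathrm{Id}|_{\mu,s}\le[S]_{\sigma,\mu},\qquad[f\circ\Phi_S^t]_{\sigma-\delta,(1-\delta)\mu}\le C[f]_{\sigma,\mu}.$$
\end{lemma}

\begin{proof}
The vector field of $\{f,g\}$ is $\pm(DX_f\,X_g-DX_g\,X_f)$. On the smaller domain, Cauchy's estimate bounds $DX_f$ by $\delta^{-1}[f]_{\sigma,\mu}$, as an operator from $|\cdot|_{\mu,s}$ to $|\cdot|_{\mu,s+1}$. With Leibniz's rule in $\eta$, this gives the first bound.

The flow exists for complex $|t|\le2$, so $f\circ\Phi_S^t$ is the sum of its Lie series. Using $l$ steps of size $\delta/l$, we bound the $l$-fold bracket of $f$ with $S$ by $C(Cl[S]_{\sigma,\mu}/\delta)^l[f]_{\sigma,\mu}$. After division by $l!$ these bounds are summable.
\end{proof}

\section{Homological equation.}\label{sec5}

Fix an even function $\chi\in C_c^\infty(-1,1)$ with $\chi(0)=1$. Write $\chi(x)=\int\varpi(t)e^{itx}dt$. Then $\varpi$ is a real Schwartz function of integral $1$. For a normal form $h$ and $0<\ka\le1$, define pointwise
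\begin{equation}\label{S}
S=-\int_\R\varpi(t)\int_0^{t/\ka}F\circ\Phi_h^{t'}\,dt'\,dt,\qquad\mathcal MF=\int_\R\varpi(t)\,F\circ\Phi_h^{t/\ka}\,dt .
\end{equation}
For fixed $\eta$, choose in each block a basis of eigenvectors of $Q_j$. Each monomial is then multiplied by some $e^{it\Delta}$ under $\Phi_h^t$. We call $\Delta$ its \emph{frequency}.

\begin{proposition}\label{homo}
Let $h$ satisfy the $C^p$ bounds of A1, with $2C_0$ in place of $C_0$. Let $F=F^T$ have only Fourier modes $|k|\le K$, $K\ge1$. Then for all $\eta\in\D$ the function $S$ is a real jet, and
$$\{S,h\}=F-\mathcal MF,\qquad[S]_{\sigma,\mu}\le CK^{n+p}\ka^{-p-1}[F]_{\sigma,\mu}.$$
If $h$ and $F$ are $\Gamma$-invariant, so is $S$. If, for a given $\eta$, all monomials of $F$ have $|\Delta|\ge\ka$, then $\mathcal MF=0$ for this $\eta$.
\end{proposition}

\begin{proof}
A Fourier mode of $F$ consists of a scalar, a vector in $\C^n$, a linear form in $\zeta$ whose gradient has regularity $s+1$, and a quadratic form whose Hessian gains one derivative. Composition with $\Phi_h^t$ multiplies it by $e^{it\lan k,\om\ran}$ and replaces $z$ by $e^{itQ}z$.

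The operator $e^{itQ}$ is an isometry of $Y_s$ and of $Y_{s+1}$, because it is unitary on each block. By Duhamel's formula, its derivatives in $\eta$ of order at most $p$ are $O((1+|t|)^p)$ on both spaces. Hence
$$[F\circ\Phi_h^t]_{\sigma,\mu}\le CK^{n+p}(1+|t|)^p[F]_{\sigma,\mu},$$
and integration gives the bound on $S$.

Differentiating $S\circ\Phi_h^t$ at $t=0$ gives $\{S,h\}=F-\mathcal MF$ at points with finitely many nonzero blocks. Both sides are continuous, since $\{S,h\}=-dh(X_S)$ and $h$ is analytic on $Y_s$. So the identity holds everywhere. Finally, $\mathcal M$ multiplies each monomial by $\chi(\Delta/\ka)$, and the last claim follows by the same density argument.
\end{proof}

Note that $S$ is defined and estimated for all $\eta$, resonant or not. No extension in the parameter will be needed.

\section{Proof of the KAM theorem.}\label{sec6}

\subsection{The KAM step.}
Given $h$, $f$, $K$ and $\ka$, let $R$ be the sum of the Fourier modes $|k|\le K$ of $f^T$. Let $\hat h$ be the part of the mean of $R$ over $\theta$ which consists of the constant, the term linear in $r$, and the terms $z_j\bar z_j$, $j\in\mathcal L$. Up to a constant, $h^+=h+\hat h$ is a normal form. Since $X_f$ gains one derivative,
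\begin{equation}\label{hath}
d(h,h^+)+[\hat h]_{\sigma,\mu}\le C[f]_{\sigma,\mu}.
\end{equation}
Define $S$ by \eqref{S} with $F=R-\hat h$. For every $\eta\in\D$ put
\begin{equation}\label{fplus}
f^+=(f-R)\circ\Phi_S^1+\int_0^1\{(1-t)\hat h+tR,S\}\circ\Phi_S^t\,dt .
\end{equation}
These operations preserve $\Gamma$-invariance. When $\mathcal MF=0$ we have $\{h,S\}=\hat h-R$, and differentiating $(h+(1-t)\hat h+tR)\circ\Phi_S^t$ in $t$ gives
\begin{equation}\label{conj}
(h+f)\circ\Phi_S^1=h^++f^+ .
\end{equation}

\subsection{Choice of parameters.}
For $l\ge0$ set
\begin{gather*}
\eps_l=\eps^{(6/5)^l},\qquad\ka_l=\eps_l^{1/(8p+8)},\qquad K_l=(\log\eps_l)^2,\\
\sigma_l=\frac\sigma2\Big(1+\frac1{l+1}\Big),\qquad\delta_l=\sigma_l-\sigma_{l+1},\qquad\mu_0=\mu,\quad\mu_{l+1}=\eps_l^{1/4}\mu_l .
\end{gather*}
We write $x\lesssim y$ for $x\le C|\log\eps_l|^Cy$, with $C$ independent of $l$. Thus $\delta_l^{-1}\lesssim1$ and $K_l\lesssim1$. Also $\delta_l|\log\eps_l|\to\infty$ as $\eps\to0$, uniformly in $l$. Starting from $h_0=h$ and $f_0=f$, the KAM step with $K_l,\ka_l$ defines $S_l$, $h_{l+1}$ and $f_{l+1}$.

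\subsection{Iterative lemma.}

\begin{lemma}\label{iter}
If $\eps$ is small enough, then for all $l$
$$[f_l]_{\sigma_l,\mu_l}\le\eps_l,\qquad[S_l]_{\sigma_l,\mu_l}\lesssim\eps_l^{7/8},\qquad d(h_l,h_{l+1})\le C\eps_l,\qquad d(h,h_l)\le\sqrt\eps .$$
Moreover \eqref{conj} holds at step $l$ outside an open set $\mathcal R_l\subset\D$, and $\sum_l\meas\mathcal R_l\le M\eps^\upsilon$.
\end{lemma}

\begin{proof}
\emph{Estimates.} Assume the bounds on $f_l$ and $d(h,h_l)$. Then \eqref{hath} and Proposition \ref{homo} give those on $d(h_l,h_{l+1})$ and $S_l$.

Let $\sigma'=\sigma_l-\delta_l/2$. On $\OO(\sigma',2\mu_{l+1})$, Lemmas \ref{jets} and \ref{flow} give
$$[f_l-f_l^T]\le4\eps_l^{5/4},\qquad[f_l^T-R]\le\eps_l^{3/2},\qquad[\{(1-t)\hat h+tR,S_l\}]\lesssim\eps_l^{11/8}.$$
The last two bounds include the factor $\eps_l^{-1/2}$ due to the smaller radius. On the same domain $[S_l]\lesssim\eps_l^{3/8}$, which is much smaller than $\delta_l$. So Lemma \ref{flow} applies in \eqref{fplus}, and
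$$[f_{l+1}]_{\sigma_{l+1},\mu_{l+1}}\lesssim\eps_l^{5/4}.$$
For small $\eps$ this is at most $\eps_{l+1}$. Summing $C\eps_l$ gives the bound on $d(h,h_{l+1})$.

\emph{Frequencies.} Let $\mathcal R_l$ be the set where, for the normal form $h_l$,
$$\dist(\lan k,\om_l\ran,\Sigma_j+\Sigma_{j'})<\ka_l\quad\text{for some }0<|k|\le K_l\text{ and }j,j'\in\mathcal L .$$
Outside $\mathcal R_l$, the monomials of $R-\hat h$ with $k\ne0$ have $|\Delta|\ge\ka_l$.

For $k=0$, A1 gives $|\Delta|\ge c_0/2$, except for the monomials of type $z_*$ or $z_*z_*$ and their conjugates. Under the first alternative of A2 these have $|\Delta|\ge\ka_0\ge\ka_l$. Under the second they do not occur: the mean of $R$ is invariant under the action of the circle on $z$, and they have nonzero weight. So $\mathcal MF=0$ outside $\mathcal R_l$.

\emph{Measure.} Let $J=\ka_l^{-\beta/(4d+4)}$, which is much larger than $K_l$. By A3, the pairs with $w_j,w_{j'}\le2J$ contribute at most
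$$CMK_l^nJ^{2d+2}\ka_l^\beta=CMK_l^n\ka_l^{\beta/2}.$$
Any other small divisor contains an eigenvalue of some $\pm Q_j$ with $w_j>2J$. By A1, its second term has the opposite sign and comes from a block with $w_{j'}>J$. Then $|\lan k,\om_l\ran+\ell|\le C/J$ for some integer $|\ell|\le CK_l$. By A3 this contributes at most $CMK_l^{n+1}J^{-\beta}$. Hence $\meas\mathcal R_l\lesssim M\eps_l^{2\upsilon}$, and we sum over $l$.
\end{proof}

\subsection{Transition to the limit.}
Let $\D'=\D\setminus\bigcup_l\mathcal R_l$ and $\eta\in\D'$. Since $S_l$ is a jet, Lemma \ref{jets} gives $[S_l]_{\sigma_l,\mu}\le\eps_l^{3/4}$ for the \emph{initial} radius $\mu$. Put $\OO_l=\OO(\sigma_l,\mu\sigma_l/\sigma)$. Then $\Phi_{S_l}^1$ maps $\OO_{l+1}$ into $\OO_l$. By Cauchy's estimate it is $\eps_l^{2/3}$-close to the identity, together with its differential, in the norm $|\cdot|_{\mu,s}$.

Therefore $\Phi^l=\Phi_{S_0}^1\circ\dots\circ\Phi_{S_{l-1}}^1$ converges uniformly on $\OO(\sigma/2,\mu/2)$. The limit $\Phi$ is real holomorphic and symplectic, and it is $\sqrt\eps$-close to the identity together with its differential. In particular it is a diffeomorphism onto its image.

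The function $h+f$ is holomorphic and bounded on $\OO(\sigma,\mu)$. So the jet of $(h+f)\circ\Phi^l$ converges to that of $(h+f)\circ\Phi$. Up to a constant the former is $h_l+f_l^T$. It tends to the normal form $h_\infty=\lim h_l$. Finally, for $k\ne0$ and $l$ large,
$$|\lan k,\om_\infty\ran|\ge\ka_l-C|k|\eps_l>0 .$$
Theorem \ref{KAM} is proved. \qed

\appendix
\section{Three nondegeneracy lemmas.}

We use twice the following fact from Kummer theory. In characteristic zero, square roots of elements of a field which lie in distinct classes modulo squares are linearly independent over that field.

\begin{lemma}\label{indep}
Let $\Omega_j(\tau)$ be as in \S\ref{lame}. The functions $1$ and $\Omega_j$, for $j\ge0$ with $e_j\ne3m$, are linearly independent over $\R$. So are the functions $\Omega_j$, $j\ge0$.
\end{lemma}

\begin{proof}
Let $\mathbb F$ be the field of meromorphic functions on $\mathcal U=\C\setminus(-\infty,-m]$. Writing $u_\alpha=\alpha\cos\varphi$ gives
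$$\dot\varphi^2=m+\tfrac\tau2(1+\cos^2\varphi).$$
For $\tau\in\mathcal U$ the right side avoids $(-\infty,0]$. So the period $T=2\pi/\Omega_0$ extends holomorphically to $\mathcal U$. So does the monodromy matrix of \eqref{hill}, as we see by taking $\varphi\in[\pi/2,5\pi/2]$ as the independent variable. At $\varphi=\pi/2$ we have $P_j=1$ and $\dot P_j=0$. By \eqref{va}, the first row of the monodromy matrix is $(\cos\Theta_j,L_j^{-1}\sin\Theta_j)$, where $\Theta_j=T\Omega_j$. Hence
\begin{equation}\label{mono}
\cos\Theta_j\in\mathbb F,\qquad\sin\Theta_j\in L_j\mathbb F .
\end{equation}

Let $j\ge1$ and $e=e_j\ne3m$. The map $\tau\mapsto\E=((\tau+m)^2-m^2)/4$ sends $\mathcal U$ onto $\C\setminus\{-m^2/4\}$ without ramification. So the class of $L_j^2$ modulo squares in $\mathbb F$ determines the set $\{\E_1,\E_2\}\setminus\{-m^2/4\}$. Since $\E_1-\E_2=(e-3m)^2/36>0$, this set is nonempty and determines the pair $(\E_1,\E_2)$. It then determines $e$, because $9\E_1-12\E_2=m(3m-e)$. Thus $1$ and these $L_j$ are linearly independent over $\mathbb F$.

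Next, $\Theta_j$ is not constant. Expanding the explicit formulas gives
$$\Omega_0=\la_0+\frac{3\tau}{8\la_0}+O(\tau^2),\qquad\Omega_j=\la_j+\frac{3\tau}{4\la_j}+O(\tau^2).$$
So $\Theta_j'(0)\ne0$ unless $\la_j^2=2m$. In that case $\sin\Theta_j(0)=\sin(2\sqrt2\pi)\ne0$, and a constant $\Theta_j$ would give $L_j\in\mathbb F$ by \eqref{mono}. Consequently $\Theta_j'=-(\cos\Theta_j)'/\sin\Theta_j$ is a nonzero element of $L_j\mathbb F$.

Multiply a relation $c+c_0\Omega_0+\sum_{j\ge1}c_j\Omega_j=0$ by $T$ and differentiate. We get $cT'+\sum_{j\ge1}c_j\Theta_j'=0$, with $0\ne T'\in\mathbb F$. So $c$ and the $c_j$ vanish, and then so does $c_0$. This is the first claim.

If $e_j=3m$, then $e^{i\sqrt mt}(\dot u_\alpha+i\sqrt m\,u_\alpha)$ solves \eqref{hill}. So $\Omega_j=\pm\sqrt m+l\Omega_0$ for some integer $l$. Since $\sqrt m\ne0$, the second claim follows from the first.
\end{proof}

\begin{lemma}\label{arith}
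Let $m'=m-(d-1)^2/4\ne0$. There is an infinite set of levels such that every finite subset $\A$ of it has the following properties. For $k\ne0$ we have $\lan k,\la\ran\notin\Z$. If a divisor $\lan k,\la\ran+\iota\la_j+\iota'\la_{j'}$ vanishes, then the levels $j,j'$ which occur in it exceed $\min\A$, and $|k_a|\ge\la_a/(4|m'|)$ for some $a\in\A$.
\end{lemma}

\begin{proof}
Let $\mathbb K=\Q(m)$. Call $a$ \emph{new} if $\la_a\notin\mathbb K(\la_0,\dots,\la_{a-1})$. If $m$ is transcendental, every level is new. If $m$ is algebraic and only finitely many levels were new, all the $\la_j$ would lie in one number field. The polynomial $Y^2-(X+\frac{d-1}2)^2-m'$ is irreducible over that field. By Hilbert's irreducibility theorem it would remain so for some $X=j\in\N$, a contradiction.

We take the new levels with $\la_a\ge8|m'|$. Then $1$ and the $\la_a$, $a\in\A$, are linearly independent over $\mathbb K$. Moreover $\la_j\in\mathbb K\la_a$ implies $j\ge a$.

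A vanishing divisor has $k\ne0$, and it splits according to the classes of the squares of its terms. A class which does not meet $\A$ cannot occur, since it would contain both $j$ and $j'$ and leave $\lan k,\la\ran=0$. So the levels which occur exceed $\min\A$. For $k_a\ne0$, the number $k_a\la_a$ is a sum of one or two terms $\pm\la_j$ with $j>a$.

Write $\la_j=j+\frac{d-1}2+\epsilon_j$. The $\epsilon_j$ have the sign of $m'$, decrease strictly in modulus, and satisfy $|\epsilon_j|\le|m'|/\la_j$. Suppose that $(|k_a|+2)|\epsilon_a|<1/2$. The half-integer parts must then cancel, so the same relation holds between the $\epsilon$'s. This forces $|k_a|=1$ and $\la_a=\la_j+\la_{j'}$, which is impossible for $j>a$. Hence $|k_a|\ge\la_a/(2|m'|)-2\ge\la_a/(4|m'|)$.
\end{proof}

\begin{lemma}\label{dense}
Let $Z^0$ be a real $\T^n$-invariant quartic form on $\bigoplus_{a\in\A}E_a$. The set of $b\in\PP_{4\max\A}$ for which
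$$Z_b=Z^0+\int b\Big(2\rho^2-\sum_a\rho_a^2\Big)$$
has a regular point, in the sense of the proof of Theorem \ref{generic}, is open and dense.
\end{lemma}

\begin{proof}
Openness is clear. We use the actions $\xi_a=\|\phi_a\|^2$, which differ from the previous ones by constant factors. The graded ring of polynomial functions on $\Sd$ is $\C[x]/(x\cdot x)$, an integral domain for $d\ge2$. So degrees add under multiplication, and a nonzero element of $E_j$ has degree $j$. We prove density by induction on $n$.

\smallskip
\emph{One level, $\A=\{j\}$.} The function $b\mapsto\max_{\|\phi\|=1}Z_b(\phi)$ is convex. By Alexandrov's theorem it is twice differentiable almost everywhere, so we may assume that it is so at $b$. Let $\phi$ be a maximizer. Then $Z_{b+b'}(\phi')\le Z_{b+b'}(\phi)+C\|b'\|^2$ for all unit $\phi'$ and small $b'$. Taking for $b'$ a small multiple of $|\phi'|^4-|\phi|^4$, we get
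$$Z_b(\phi')\le Z_b(\phi)-c\big\||\phi'|^4-|\phi|^4\big\|^2 .$$
So the kernel of the Hessian of $Z_b$ at $\phi$, on projective space, lies in
$$\mathcal V=\{v\in E_j:\ v\perp\phi,\ \re(\bar\phi v)=0\}.$$

We claim that an identity $\sum_i|v_i|^2=\re(\bar\phi v')$, with $v_i\in\mathcal V$ and $v'\in E_j$, forces all $v_i=0$. View these functions as homogeneous harmonic polynomials. Write $\phi=q\phi_1$, where $q$ is the greatest common divisor of $\re\phi$ and $\im\phi$. The condition $\re(\bar\phi v_i)=0$ gives $v_i=iq_i\phi_1$, with $q_i$ real of the same degree as $q$.

Every nonconstant factor of a nonzero real homogeneous harmonic polynomial changes sign. This observation of Brelot and Choquet holds because otherwise the polynomial would not be orthogonal to the cofactor. So $q$ is square-free, and each of its irreducible factors changes sign. Such a factor divides every real polynomial which vanishes on its real zero set \cite[Theorem 4.5.1]{BCR}. By the assumed identity, $v_i$ vanishes wherever $q$ does. As $\re\phi_1$ and $\im\phi_1$ are coprime, $q$ divides $q_i$. So $v_i$ is a multiple of $\phi$, and hence zero. This proves the claim.

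By the claim, the compact convex hull of $\{|\phi|^2|v|^2:v\in\mathcal V,\ \|v\|=1\}$ does not meet the subspace $\{|\phi|^2\re(\bar\phi v'):v'\in E_j\}$. Choose $b'\in\PP_{4j}$ orthogonal to this subspace and having negative scalar product with that hull. Then $\phi$ is a critical point of $\int b'|\phi|^4$, with Hessian negative definite on $\mathcal V$. So $\phi$ is a nondegenerate local maximum of $Z_{b+tb'}$ for small $t>0$. The critical value is $V=c\,\xi^2$. Adding a small constant to $b$ if necessary, we ensure $c\ne0$.

\smallskip
\emph{Adding a level.} Let $\A=\A'\cup\{j\}$ with $j>j'=\max\A'$. Write $\phi_j=\sqrt{\xi_j}\,\Psi$ with $\|\Psi\|=1$. By invariance,
$$Z_b=Z'(\phi')+\xi_j\lan\mathsf B(\phi')\Psi,\Psi\ran+\xi_j^2Z''(\Psi),$$
where $\phi'=(\phi_a)_{a\in\A'}$ and $\mathsf B$ is Hermitian. By induction we may assume that $Z'$ has a regular point $\xi'$, with maximizer $\phi'$. Put $\rho'=\sum_{a\in\A'}\rho_a$, which has degree $2j'$.

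Suppose that the top eigenspace of $\mathsf B(\phi')$ contains orthonormal vectors $v_1,v_2$. The polynomial $\rho'v_1\bar v_2$ has degree $2j'+2j>4j'$. So there is a real $b'\in E_{2j'+2j}$ with $\int b'\rho'v_1\bar v_2\ne0$. Adding $tb'$ to $b$ leaves $Z'$ unchanged, and adds to $\mathsf B$ the compression of $4tb'\rho'$. This compression is not scalar on the top eigenspace, so the multiplicity drops for small $t\ne0$. Repeating, we make the top eigenvalue simple. Let $\Psi$ be a unit eigenvector for it.

Divide the critical point equation in $\Psi$ by $\xi_j$. At $\xi_j=0$ the resulting system has a block triangular invertible Jacobian. This gives a branch of critical points, smooth in $(\xi',\xi_j)$ up to $\xi_j=0$. For small $\xi_j>0$ they are nondegenerate local maxima. Indeed the two diagonal blocks of the Hessian are negative definite, of sizes $1$ and $\xi_j$, and the off-diagonal block is $O(\xi_j)$. Let $V$ be the critical value.

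Finally, choose a real $b'\in E_{4j}$ with $\int b'|\Psi|^4\ne0$. Adding $tb'$ to $b$ changes $Z_b$ only by $t\xi_j^2\int b'|\Psi|^4$, since all other terms have degree less than $4j$. So it changes $V''(\xi',0)$ only in the entry $(j,j)$, by $2t\int b'|\Psi|^4$. The complementary minor is nonzero by induction. Hence $\det V''(\xi',0)\ne0$ for all but one value of $t$, and $(\xi',\xi_j)$ is regular for small $\xi_j>0$.
\end{proof}

\end{document}
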